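\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Zt}{\mathbb{Z}_2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem \ref{qirigid}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quasi-isometric rigidity of irreducible extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q<\Out(\F)$ be finitely generated, not virtually cyclic, and contain an atoroidal fully irreducible element. We prove that every quasi-isometry of the extension $\Gamma_Q$ which coarsely respects the cosets of $\F$ is at bounded distance from an isomorphism between finite index subgroups. This applies, for instance, to the hyperbolic free-by-free groups of Bestvina--Feighn--Handel. If $Q$ is also finitely presented, infinitely ended and not virtually free, then every quasi-isometry respects the cosets, and every finitely generated group quasi-isometric to $\Gamma_Q$ is virtually isomorphic to it. These are counterparts for free groups of theorems of Farb--Mosher, Mosher and Margolis on surface groups.
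\end{abstract}

\section{Introduction}

Fix a free group $\F$ of finite rank at least $3$. The preimage $\Gamma_Q<\Aut(\F)$ of a subgroup $Q<\Out(\F)$ is an extension
\[1\to\F\to\Gamma_Q\to Q\to1 .\]
An outer automorphism is \emph{fully irreducible} if no nonzero power fixes the conjugacy class of a nontrivial proper free factor. It is \emph{atoroidal} if no nonzero power fixes a nontrivial conjugacy class. The dynamics of such elements and of their relative versions produce many subgroups $Q$ for which $\Gamma_Q$ is hyperbolic \cite{BFH,DT} or relatively hyperbolic \cite{Gh,GG}.

Those results pass from the subgroup $Q$ to the geometry of $\Gamma_Q$. This paper goes the other way and asks whether the geometry determines the extension. For closed surface groups, Farb and Mosher \cite{FM} showed that it does when the quotient is a Schottky group. Mosher \cite{Mo} then described the fiber respecting quasi-isometries of all irreducible surface group extensions.

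Let $\F'$ be a nonabelian free group of finite rank, and let $Q<\Out(\F)$ and $Q'<\Out(\F')$ be finitely generated. A quasi-isometry $f\colon\Gamma_Q\to\Gamma_{Q'}$ is \emph{fiber respecting} if, for some $D$, the image of every coset of $\F$ is within Hausdorff distance $D$ of a coset of $\F'$. Our main result is the following.

\begin{thma}
Suppose that $Q<\Out(\F)$ is finitely generated, is not virtually cyclic, and contains an atoroidal fully irreducible element. Let $Q'<\Out(\F')$ be any finitely generated subgroup. Then every fiber respecting quasi-isometry $\Gamma_Q\to\Gamma_{Q'}$ agrees, up to bounded distance, with an isomorphism from a finite index subgroup of $\Gamma_Q$ onto a finite index subgroup of $\Gamma_{Q'}$.
\end{thma}

No hyperbolicity is assumed. By work of Handel--Mosher \cite{HM} and Uyanik \cite{Uy}, the hypotheses exclude only three kinds of finitely generated subgroups: virtually cyclic ones, those which virtually fix a proper free factor, and those which come from a surface with one boundary component. Some form of irreducibility is necessary (Remark \ref{reducible}).

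\textbf{Idea of proof: }
Each coset of $\F$ in $\Gamma_Q$ gives a metric on $\F$. We study the group $N$ of homeomorphisms of $\partial\F$ which have uniformly bounded distortion in all these metrics. A fiber respecting quasi-isometry conjugates $N$ to the corresponding group for $Q'$, so the main task is to show that $\F$ has finite index in $N$ (Theorem \ref{finite}).

First we bound the distortion of all elements of $N$ by a single constant. Three transverse limit trees give three partial orders along each line of $\F$. These orders are exactly $N$-invariant, and the lengths of their chains recover the word metric. It follows that $N$ acts on a locally finite tree. Next we show that this action is proper. The $N$-orbit of an attracting lamination has only linearly many segments of each length, up to translation. Counting the segments which can be continued in two ways shows that an element fixing a long leaf segment fixes the whole leaf. Since no finitely generated subgroup of infinite index carries a leaf, such an element is trivial.

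In Section \ref{applications} we apply Theorem A to groups which are only assumed to be quasi-isometric to $\Gamma_Q$. For a large class of quotients no condition on the quasi-isometry is needed.

\begin{thmb}
Let $Q$ be as in Theorem A. Suppose also that $Q$ is finitely presented, has infinitely many ends, and is not virtually free. Then every quasi-isometry of $\Gamma_Q$ is at bounded distance from an isomorphism between finite index subgroups. Every finitely generated group quasi-isometric to $\Gamma_Q$ is virtually isomorphic to $\Gamma_Q$.
\end{thmb}

Here $G$ is \emph{virtually isomorphic} to $\Gamma$ if the quotient of $G$ by a finite normal subgroup is abstractly commensurable with $\Gamma$. Examples exist in every rank, for instance with $Q\cong\mathbb Z^2*\mathbb Z$ (Remark \ref{examples}).

\textbf{Idea of proof: }
The group $Q$ splits over finite subgroups with a one-ended vertex group. A cohomological argument shows that the preimage of this vertex group cannot be coarsely separated by a tree. Hence quasi-isometries permute its cosets and those of the other large vertex groups. The cosets of $\F$ are coarse intersections of these.

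When $Q$ is virtually free we do \emph{not} prove that all quasi-isometries respect fibers. For free-by-free groups we therefore obtain rigidity of the pair $(\Gamma_Q,\F)$, in Corollary \ref{freebyfree}, and not of the group alone.

Theorem A is modelled on Mosher's theorem \cite{Mo}, and Theorem \ref{qirigid} on its application by Margolis \cite{Ma} to surface groups extended by infinitely ended groups. The proofs for surfaces use the singular flat structure of a pseudo-Anosov map, which has no analogue for an atoroidal automorphism. For free groups the closest earlier result is that of Cashen and Macura \cite{CM}. They determine when the quasi-isometries preserving a pattern of periodic lines are conjugate to isometries; the resulting group need not be discrete. The idea of getting uniformity from an exactly invariant combinatorial cross-ratio appears in work of Mj \cite{Mj}, with a different construction. Counting segments with two continuations goes back to Morse and Hedlund \cite{MH}. Recognizing edge spaces as intersections of vertex spaces follows Mosher, Sageev and Whyte \cite{MSW2}.

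\section{Preliminaries}

\subsection{Marked trees and triples}
A \emph{marked tree} is a locally finite metric simplicial tree, without vertices of valence one, on which $\F$ acts freely and cocompactly by isometries. Its boundary is identified with $\partial\F$. Fix a basis of $\F$ and let $T$ be the Cayley tree. The group $\Aut(\F)$ acts faithfully on $\partial\F$, and conjugation by $w\in\F$ acts as $w$ does. We therefore regard $\F<\Aut(\F)$ as groups of homeomorphisms of $\partial\F$.

Let $\Theta$ be the set of triples $\tau=\alpha\beta\gamma$ of distinct points of $\partial\F$. For a marked tree $S$, let $m_S(\tau)\in S$ be the center of the tripod spanned by $\tau$, and put
\[d_S(\tau,\tau')=\dist(m_S(\tau),m_S(\tau')).\]
A quasi-isometry between trees preserves centers up to an error depending only on its constants. In particular, any two of the pseudometrics $d_S$ agree up to multiplicative and additive constants.

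For $\alpha\ne\beta$ and $\gamma,\gamma'\notin\{\alpha,\beta\}$, let $x_S(\alpha,\beta;\gamma,\gamma')$ be the signed distance from $m_S(\alpha\beta\gamma)$ to $m_S(\alpha\beta\gamma')$ along the line from $\alpha$ to $\beta$. We write $x_S(\gamma,\gamma')$ when the line is understood. This function is \emph{additive}: $x_S(\gamma,\gamma'')=x_S(\gamma,\gamma')+x_S(\gamma',\gamma'')$.

If $x_S(\gamma,\gamma')>0$, then $m_S(\alpha\gamma\gamma')=m_S(\alpha\beta\gamma)$. Considering the three possible signs gives, for $\gamma\neq\gamma'$,
\begin{equation}\label{signed}
x_S(\gamma,\gamma')=d_S(\alpha\beta\gamma',\alpha\gamma\gamma')-d_S(\alpha\beta\gamma,\alpha\gamma\gamma').
\end{equation}
We omit the subscript when $S=T$, and write $x^+=\max(x,0)$. We have
\begin{equation}\label{max}
d(\tau,\tau')=\max x^+(\alpha,\beta;\gamma,\gamma'),
\end{equation}
where $\alpha,\gamma$ range over entries of $\tau$ and $\beta,\gamma'$ over entries of $\tau'$, all four distinct. (An empty maximum is $0$.) Indeed, $x^+$ is the distance between the lines $(\alpha,\gamma)$ and $(\beta,\gamma')$, which contain the two centers. If the centers differ, equality is reached by choosing in each triple two ends which point away from the other center.

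\subsection{Controlled homeomorphisms}
A homeomorphism $h\colon\partial\F\to\partial\F'$ is \emph{$K$-controlled} if
\[d(h\tau,h\tau')\le K\,d(\tau,\tau')+K\quad\text{for all }\tau,\tau',\]
and the same holds for $h^{-1}$. A family is \emph{uniformly controlled} if one $K$ works for all its members. It is \emph{bounded} if, in addition, the centers $m(h\tau_0)$ form a bounded set for some fixed triple $\tau_0$. Both properties pass to inverses and to compositions of two families. The boundary maps of quasi-isometries $\F\to\F'$ with common constants are uniformly controlled. They form a bounded family if these quasi-isometries send $1$ to $1$.

\subsection{Train tracks and the attracting lamination}
Let $\phi\in\Out(\F)$ be fully irreducible. By \cite{BH} it has a train track representative on a marked metric graph which stretches every edge by the same factor $\lambda>1$. Let $S$ be the universal cover and $P\colon S\to S$ a lift of this map. Let $\Phi\in\Aut(\F)$ be the representative of $\phi$ with $P(wp)=\Phi(w)P(p)$.

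The map $P$ is a $\lambda$-Lipschitz quasi-isometry with boundary map $\Phi$, so it preserves centers up to some error $C_0$. With $C_1=C_0/(\lambda-1)$, it follows that
\begin{align}
d_S(\Phi\tau,\Phi\tau')+2C_1&\le\lambda\,\bigl(d_S(\tau,\tau')+2C_1\bigr),\label{lip}\\
\dist\bigl(P^n(m_S(\tau)),\,m_S(\Phi^n\tau)\bigr)&\le C_1\lambda^n\qquad(n\ge0).\label{bbt}
\end{align}

The \emph{attracting lamination} $\Lambda$ consists of the lines in $S$ whose finite subpaths are all $\F$-translates of subpaths of iterates $P^n(e)$ of edges. Its members are called \emph{leaves}. Viewed as pairs of points of $\partial\F$, they define lines in every marked tree.

\begin{lemma}[{\cite[Section 1 and Proposition 2.4]{BFH}}]\label{lam}
The set $\Lambda$ is nonempty, closed and $\F$-invariant, and the following hold.
\begin{enumerate}
\item $\Phi\Lambda=\Lambda$, and $P^n$ maps each leaf $\ell$ onto $\Phi^n\ell$, multiplying all distances along it by $\lambda^n$.
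\item In any marked tree, given a finite segment $\sigma$ of a leaf, every sufficiently long leaf segment contains an $\F$-translate of $\sigma$, with one of its two orientations.
\item If both ends of a leaf lie in the boundary of a finitely generated subgroup $H<\F$, then $H$ has finite index.
\end{enumerate}
\end{lemma}

\subsection{Transverse limit trees}
Write $\|w\|_S$ for translation length in $S$. The limit
\[\|w\|_\phi=\lim_{n\to\infty}\lambda^{-n}\|\Phi^n(w)\|_S\]
is the length function of an $\mathbb R$-tree $T_\phi$. Its projective class is one of the two fixed points of $\phi$ in the boundary of outer space.

\begin{lemma}\label{three}
Let $Q<\Out(\F)$ contain the atoroidal fully irreducible element $\phi$, and suppose that $Q$ is not virtually cyclic. Then there are $\theta_1,\theta_2,\theta_3\in\Gamma_Q$ and $\epsilon>0$ such that
\[\|\theta_i(w)\|_\phi+\|\theta_j(w)\|_\phi\ge\epsilon\|w\|_T\qquad\text{for all }w\in\F\text{ and }i\ne j.\]
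\end{lemma}

\begin{proof}
The stabilizer of the projective class of $T_\phi$ is virtually cyclic \cite{BFH,KL2}. So we can choose the $\theta_i$ such that the three translates of $T_\phi$ are projectively distinct.

We use two results of Kapovich and Lustig. By \cite[Theorem 1.3]{KL1}, there is a unique projective current having zero intersection number with $T_\phi$, and $T_\phi$ is the unique projective tree having zero intersection number with that current. Hence no nonzero current has zero intersection number with two of our translates. By \cite[Theorem 1.4]{KL1}, the sum of the length functions of two trees with this property is bilipschitz equivalent to $\|\cdot\|_T$.
\end{proof}

\subsection{Quasi-actions on trees}
A \emph{quasi-action} of a group on a metric space assigns to its elements quasi-isometries with common constants, compatibly with multiplication up to a uniformly bounded error. A tree is \emph{bushy} if every point is uniformly close to a vertex with at least three unbounded complementary components.

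\begin{theorem}[{\cite[Theorem 1]{MSW}}]\label{msw}
A cobounded quasi-action of any group on a bushy tree of bounded valence is conjugate, by a coarsely equivariant quasi-isometry, to an action by automorphisms on a bushy tree of bounded valence.
\end{theorem}

\section{Fiber respecting quasi-isometries}

\textbf{Standing assumption: } $Q<\Out(\F)$ is finitely generated, is not virtually cyclic, and contains an atoroidal fully irreducible element $\phi$. We write $\Gamma=\Gamma_Q$ and keep the notation $S,P,\Phi,\lambda,\Lambda,\theta_i$ from Section 2.

\begin{definition}
For any subgroup $R$ of the outer automorphism group of a free group, let $N_R$ be the set of homeomorphisms $h$ of the boundary such that the family $\{g^{-1}hg : g\in\Gamma_R\}$ is uniformly controlled. Put $N=N_Q$.
\end{definition}

The set $N$ is a group, it contains $\F$, and $\Gamma$ normalizes it. Note that the control constant in the definition is allowed to depend on $h$.

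\begin{theorem}\label{finite}
The group $\F$ has finite index in $N$.
\end{theorem}

To begin the proof, define for $i=1,2,3$
\begin{align*}
\delta_i(\tau,\tau')&=\lim_{n\to\infty}\lambda^{-n}d_S(\Phi^n\theta_i\tau,\Phi^n\theta_i\tau'),\\
x_i(\alpha,\beta;\gamma,\gamma')&=\lim_{n\to\infty}\lambda^{-n}x_S\bigl(\Phi^n\theta_i(\alpha,\beta;\gamma,\gamma')\bigr).
\end{align*}
The first limit exists by \eqref{lip}, and then the second exists by \eqref{signed}. Each $\delta_i$ is an $\F$-invariant pseudometric. Each $x_i$ is additive, satisfies \eqref{signed} with $\delta_i$ in place of $d_S$, and has absolute value $\delta_i(\alpha\beta\gamma,\alpha\beta\gamma')$.

\begin{lemma}\label{delta}
There are constants $C,C'>0$ such that the following hold.
\begin{enumerate}
\item $\delta_i\le Cd+C$.
\item $\delta_i+\delta_j\ge\epsilon d-C'$ for $i\ne j$.
\item If $x(\gamma,\gamma')\ge0$, then $x_i(\gamma,\gamma')\ge-C$.
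\item For $\gamma\ne\gamma'$, we have $x_i(\gamma,\gamma')>0$ if and only if
\[\delta_i(\alpha\beta\gamma,\alpha\beta\gamma')>0\quad\text{and}\quad\delta_i(\alpha\beta\gamma,\alpha\gamma\gamma')=0.\]
\item Every $h\in N$ preserves the relation $x_i(\alpha,\beta;\gamma,\gamma')>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{lip} we have $\delta_i(\tau,\tau')\le d_S(\theta_i\tau,\theta_i\tau')+2C_1$, and $\theta_i$ is controlled.

(2) Fix a triple $\tau_0$ with center $1\in T$. By (1) and $\F$-invariance, it suffices to treat the pairs $\tau_0,w\tau_0$ with $w\ne1$. Choose a basis letter or inverse basis letter $s$ such that the word $ws$ is cyclically reduced. Displacement is at least translation length, so $\delta_i(\tau_0,ws\tau_0)\ge\|\theta_i(ws)\|_\phi$. Also $\delta_i(w\tau_0,ws\tau_0)\le2C$ by (1). Now apply Lemma \ref{three}, using $\|ws\|_T>d(\tau_0,w\tau_0)$.

(3) If $x(\gamma,\gamma')=0$, then $|x_i|\le C$ by (1). If $x(\gamma,\gamma')>0$, then $d(\alpha\beta\gamma,\alpha\gamma\gamma')=0$, so the claim follows from (1) and \eqref{signed}.

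(4) If $x_i>0$, then the approximating values of $x_S$ are eventually positive. The images of $\alpha\beta\gamma$ and $\alpha\gamma\gamma'$ then have the same center, so their $\delta_i$-distance is $0$. Conversely, if the two conditions hold, then $x_i\neq0$, and $x_i\ge0$ by \eqref{signed}.

(5) For $g=\Phi^n\theta_i\in\Gamma$, the maps $ghg^{-1}$ are uniformly controlled. Hence
\[d_S(gh\tau,gh\tau')\le Kd_S(g\tau,g\tau')+K\]
with $K$ independent of $n$. Dividing by $\lambda^n$ gives $\delta_i(h\tau,h\tau')\le K\delta_i(\tau,\tau')$. The same holds for $h^{-1}$. So $h$ preserves both the vanishing and the nonvanishing of $\delta_i$, and (4) applies.
\end{proof}

\begin{proposition}\label{uniform}
The group $N$ is uniformly controlled.
\end{proposition}

\begin{proof}
Fix a line $(\alpha,\beta)$, and call $m(\alpha\beta\gamma)$ the \emph{projection} of $\gamma$. For $i\ne j$, write $\gamma\prec_{ij}\gamma'$ if $x_i(\gamma,\gamma')>0$ and $x_j(\gamma,\gamma')>0$. By additivity this is a strict partial order. Let $c(\alpha,\beta;\gamma,\gamma')$ be the supremum of the numbers $n$ for which there are a pair $i\ne j$ and a chain
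\begin{equation}\label{chain}
\gamma\prec_{ij}\gamma_1\prec_{ij}\dots\prec_{ij}\gamma_n\prec_{ij}\gamma',
\end{equation}
with $c=0$ if there is no such chain. By Lemma \ref{delta}(5), the function $c$ is $N$-invariant. We shall find a constant $B$ with
\begin{equation}\label{compare}
B^{-1}x^+-B\le c\le Bx^++B .
\end{equation}
This gives $x^+\circ h\le B^2x^++2B^2$ for all $h\in N$, and \eqref{max} then proves the proposition.

\textbf{Step 1: the upper bound.}
By Lemma \ref{delta}(2), there is an integer $R$ such that $\delta_i+\delta_j\le2C$ implies $d\le R$.

Suppose that $\eta\prec_{ij}\eta'$ and $x(\eta,\eta')\le0$. By Lemma \ref{delta}(3), both $x_i(\eta,\eta')$ and $x_j(\eta,\eta')$ lie in $(0,C]$, so $|x(\eta,\eta')|\le R$. Thus $\eta\prec_{ij}\eta'$ always implies $x(\eta,\eta')\ge-R$. The projections of the points in the chain \eqref{chain} therefore lie in an interval of length at most $x^+(\gamma,\gamma')+2R$.

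Now suppose that $\gamma_k\prec_{ij}\gamma_l$ have the same projection $v$. By Lemma \ref{delta}(4), the triples $\alpha\beta\gamma_k$ and $\alpha\gamma_k\gamma_l$ are at distance $0$ for both $\delta_i$ and $\delta_j$. So their centers in $T$ are at most $R$ apart. The first center is $v$, and the second is the point where the rays from $v$ to $\gamma_k$ and $\gamma_l$ separate. Hence these rays meet the sphere of radius $R+1$ about $v$ in different vertices. This bounds the number of points of the chain with a given projection, and proves the upper bound.

\textbf{Step 2: the lower bound.}
Choose an integer $L$ such that $d\ge L$ implies $\delta_i+\delta_j\ge6C$ for all $i\neq j$. Assume $x(\gamma,\gamma')>0$ and put $k=\lfloor x(\gamma,\gamma')/L\rfloor$. Choose $\eta_0=\gamma,\eta_1,\dots,\eta_k$ with $x(\eta_s,\eta_{s+1})=L$.

For each $s$, at least two indices $i$ satisfy $|x_i(\eta_s,\eta_{s+1})|\ge3C$. For these indices $x_i(\eta_s,\eta_{s+1})\ge3C$, by Lemma \ref{delta}(3). Some pair $\{i,j\}$ has this property for at least $k/3$ values $s_1<s_2<\cdots$. Additivity and Lemma \ref{delta}(3) give
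\[x_i(\eta_{s_t},\eta_{s_{t+1}})\ge2C,\qquad x_i(\eta_{s_t},\gamma')\ge2C,\qquad x_i(\gamma,\eta_{s_2})\ge C,\]
and likewise for $j$. Thus $\eta_{s_2},\eta_{s_3},\dots$ is a chain between $\gamma$ and $\gamma'$, and $c\ge k/3-1$.
\end{proof}

\begin{corollary}\label{tree}
There is a marked tree $Y$, with edges of length one, on which $N$ acts by automorphisms, extending the action of $\F$ and inducing the given action on $\partial\F$.
\end{corollary}

\begin{proof}
For each vertex $v$ of $T$ choose a triple $\tau_v$ with center $v$, and put $h\cdot v=m(h\tau_v)$. By Proposition \ref{uniform} this defines a quasi-action of $N$ on $T$. It extends the action of $\F$ on the vertices, so it is cobounded. If $v_n\to\alpha$, then two entries of $\tau_{v_n}$ tend to $\alpha$, so $h\cdot v_n\to h\alpha$.

Apply Theorem \ref{msw}, and let $Y$ be the union of all lines in the resulting tree. The group $\F$ acts properly and cocompactly on $Y$. It acts freely because it is torsion free.
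\end{proof}

Let $\mathcal L=N\Lambda$ be the set of all $N$-translates of leaves. Since $\Phi$ normalizes $N$, we have $\Phi\mathcal L=\mathcal L$. An \emph{$n$-segment} is an oriented geodesic in $Y$ with $n$ edges which lies in a line of $\mathcal L$. Let $t(n)$ be the number of $\F$-orbits of $n$-segments.

\begin{lemma}\label{linear}
There is a constant $B$ with $t(n)\le Bn$ for all $n\ge1$.
\end{lemma}

\begin{proof}
In this proof $K_1,K_2,\dots$ are constants independent of $k$ and $n$. Choose equivariant Lipschitz quasi-isometries $u\colon Y\to S$ and $u'\colon S\to Y$. Put $P_k=u'P^ku$. This is a quasi-isometry of $Y$ with boundary map $\Phi^k$, and $P_k(wy)=\Phi^k(w)P_k(y)$. It is $K_1\lambda^k$-Lipschitz, and \eqref{bbt} gives
\begin{equation}\label{bbtY}
\dist\bigl(P_k(m_Y(\tau)),\,m_Y(\Phi^k\tau)\bigr)\le K_1\lambda^k .
\end{equation}

Say that the triples $\alpha\beta\gamma$ lie \emph{on} the line $(\alpha,\beta)$. If $\tau,\tau'$ lie on a leaf, then Lemma \ref{lam}(1) and \eqref{bbt} give $d_S(\Phi^k\tau,\Phi^k\tau')\ge\lambda^k(d_S(\tau,\tau')-2C_1)$. Consequently
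\begin{equation}\label{expand}
d_Y(\tau,\tau')\le K_2\lambda^{-k}d_Y(\Phi^k\tau,\Phi^k\tau')+K_2 .
\end{equation}
For $h\in N$, both $h$ and $\Phi^kh\Phi^{-k}$ are isometries of $Y$. So neither side of \eqref{expand} changes when $\tau,\tau'$ are replaced by $h\tau,h\tau'$. Hence \eqref{expand} holds on every line of $\mathcal L$.

Choose $k\geq0$ with $\lambda^{k-1}<n\le\lambda^k$. Let $\sigma$ be an $n$-segment. It lies in a line $\Phi^k\ell$ with $\ell\in\mathcal L$. The path $P_k(\ell)$ joins the two ends of $\Phi^k\ell$, so the set $Z=\{y\in\ell:P_k(y)\in\sigma\}$ is nonempty. Every point of $\ell$ is uniformly close to the center of a triple on $\ell$. By \eqref{bbtY} and \eqref{expand}, the diameter of $Z$ is therefore bounded independently of $n$.

Thus $Z$ lies in the interior of an edge path $[a,b]\subset\ell$ of length at most $K_3$. The images under $P_k$ of the two remaining rays of $\ell$ avoid $\sigma$ and converge to the two ends of $\Phi^k\ell$. It follows that $\sigma$ is contained in the geodesic from $P_k(a)$ to $P_k(b)$, which has length at most $K_4n$. The number of $\F$-orbits of such paths $[a,b]$ is bounded, and each resulting geodesic contains at most $2(K_4n+1)$ oriented segments with $n$ edges.
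\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
For an oriented finite edge path $\sigma$ which is a geodesic in $Y$, let $N_\sigma$ be its pointwise stabilizer. Let $r(\sigma)<\infty$ be the number of $\F$-orbits in the set $N\sigma$. If $\sigma\subset\sigma'$, then the map $h\sigma'\mapsto h\sigma$ is $\F$-equivariant and onto, and its fibers have $[N_\sigma:N_{\sigma'}]$ elements. As $\F$ acts freely,
\begin{equation}\label{index}
r(\sigma')=r(\sigma)\,[N_\sigma:N_{\sigma'}].
\end{equation}

\textbf{Step 1: $r$ is bounded on leaf segments.}
Every $n$-segment extends at its terminal end to an $(n+1)$-segment. Call it \emph{special} if it does so in more than one way. The number of $\F$-orbits of special $n$-segments is at most $t(n+1)-t(n)$. By Lemma \ref{linear}, this difference is at most $B+1$ for infinitely many $n$.

For every $n$, some special $n$-segment $\sigma_n$ lies in a leaf. Suppose not. An oriented leaf $\ell$ contains two positively oriented $n$-segments $\sigma$ and $w\sigma$ with $1\ne w\in\F$. By uniqueness of extensions, $\ell$ and $w\ell$ agree from $w\sigma$ onwards. Then $\ell$ shares a ray with the axis of $w$. Since $\Lambda$ is closed, this axis is a leaf, contradicting Lemma \ref{lam}(3).

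All $N$-translates of a special segment are special. Hence $r(\sigma_n)\le B+1$ for infinitely many $n$. By Lemma \ref{lam}(2) and \eqref{index}, we get $r(\sigma)\le B+1$ for every leaf segment $\sigma$.

\textbf{Step 2: stabilizers of long leaf segments are trivial.}
Choose a leaf segment on which $r$ is maximal. By Lemma \ref{lam}(2), there is $L$ such that every leaf segment of length at least $L$ contains a translate of it, and so also has maximal $r$. By \eqref{index}, we have $N_\sigma=N_{\sigma'}$ whenever $\sigma\subset\sigma'$ are leaf segments of length at least $L$.

Form a locally finite graph whose vertices are the unoriented leaf segments of length $L$. Each leaf segment of length $L+1$ gives an edge joining its two subsegments. The group $\F$ acts freely on this graph with finite quotient. Let $\mathcal R$ be a component. Its stabilizer $H<\F$ acts freely and cocompactly on $\mathcal R$, so $H$ is finitely generated.

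Let $W\subset Y$ be the union of the segments in $\mathcal R$. It is an $H$-cocompact subtree, and it contains every leaf through one of these segments. By Lemma \ref{lam}(3), the group $H$ has finite index, so $W$ is coarsely dense in $Y$. All segments $\sigma$ in $\mathcal R$ have the same stabilizer $N_\sigma$. This group fixes $W$ pointwise, so it acts trivially on $\partial\F$. Therefore $N_\sigma=1$, and $[N:\F]=r(\sigma)<\infty$.
\end{proof}

Let $A$ be the normalizer of $N$ in the homeomorphism group of $\partial\F$. It contains $\Gamma$.

\begin{lemma}\label{bounded}
Every bounded subset of $A$ is finite.
\end{lemma}

\begin{proof}
A coset $\F h$ contains only finitely many members of a bounded family. So bounded subsets of $N$ are finite, by Theorem \ref{finite}. If $a$ ranges over a bounded subset of $A$ and $s$ over the basis of $\F$, then $asa^{-1}$ ranges over a bounded subset of $N$.

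It remains to see that the elements $asa^{-1}$ determine $a$. A homeomorphism commuting with $\F$ fixes the attracting fixed point of each nontrivial element. These points are dense, so it is the identity.
\end{proof}

Next we record how a fiber respecting quasi-isometry acts on the boundary of the fiber. Two cosets of a normal subgroup which come within distance $D$ of each other are at Hausdorff distance at most $D$. It follows that compositions and coarse inverses of fiber respecting quasi-isometries are fiber respecting. Write $\Gamma'=\Gamma_{Q'}$.

\begin{lemma}\label{boundary}
A fiber respecting quasi-isometry $f\colon\Gamma\to\Gamma'$ induces a homeomorphism $\partial f\colon\partial\F\to\partial\F'$. This construction respects composition and is unchanged when $f$ is moved a bounded distance. The maps
\[f(g)^{-1}\circ\partial f\circ g\qquad(g\in\Gamma)\]
lie in a bounded family which depends only on $D$ and the quasi-isometry constants of $f$. Moreover $\partial f\,N\,(\partial f)^{-1}=N_{Q'}$.
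\end{lemma}

\begin{proof}
For $g\in\Gamma$ and $w\in\F$, choose $f_g(w)\in\F'$ within distance $2D$ of $f(g)^{-1}f(gw)$, with $f_g(1)=1$. On each fiber, the word metric is coarsely equivalent to the metric induced from the extension. So the maps $f_g\colon\F\to\F'$ are coarse equivalences with common moduli. Hence they are quasi-isometries with common constants, and their boundary maps $\partial f_g$ form a bounded family.

For fixed $g$, the map
\[\F\to\F',\qquad w\mapsto f(g)\,f_g(g^{-1}wg)\,f(g)^{-1},\]
is at bounded distance from $w\mapsto f(wg)$, and hence from $f|_\F$. Its boundary map $f(g)\circ\partial f_g\circ g^{-1}$ is therefore independent of $g$. Call it $\partial f$. It is the boundary map of any map $\F\to\F'$ at bounded distance from $f|_\F$. This proves everything but the last assertion.

Put $h=\partial f$. For $n'\in N_{Q'}$ and $g\in\Gamma$ we have
\[g^{-1}(h^{-1}n'h)g=(\partial f_g)^{-1}\bigl(f(g)^{-1}n'f(g)\bigr)\,\partial f_g .\]
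These maps are uniformly controlled as $g$ varies, so $h^{-1}N_{Q'}h\subset N$. A coarse inverse of $f$ gives the opposite inclusion.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $f\colon\Gamma\to\Gamma'$ be fiber respecting and put $h=\partial f$. Since $\Gamma'$ normalizes $N_{Q'}$, Lemma \ref{boundary} shows that $\Gamma''=h^{-1}\Gamma'h$ is a subgroup of $A$. Define $f''(g)=h^{-1}f(g)h\in\Gamma''$. The elements
\[f''(g)^{-1}g=h^{-1}\circ\bigl(f(g)^{-1}\circ h\circ g\bigr)\qquad(g\in\Gamma)\]
form a bounded subset $\Sigma$ of $A$. By Lemma \ref{bounded}, $\Sigma$ is finite.

Thus $\Gamma\subset\Gamma''\Sigma$. As $f$ is coarsely onto, we also have $\Gamma''\subset\Gamma\Sigma'$ for some finite set $\Sigma'$. Hence $\Gamma_0=\Gamma\cap\Gamma''$ has finite index in both groups. The map $g\mapsto hgh^{-1}$ is an isomorphism from $\Gamma_0$ onto a finite index subgroup of $\Gamma'$. For $g\in\Gamma_0$, the element $f(g)^{-1}hgh^{-1}$ lies in the finite set $h\Sigma h^{-1}\cap\Gamma'$. So this isomorphism is at bounded distance from $f$.
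\end{proof}

\begin{remark}\label{reducible}
Theorem A fails for some reducible subgroups. Let $F_0$ be a free group and $R<\Aut(F_0)$ a finitely generated subgroup which injects into $\Out(F_0)$. Let $R$ act diagonally on $\F=F_0*F_0*F_0$. The extension is the amalgam of three copies of $F_0\rtimes R$ along $R$.

Each coset of $R$ cuts its Cayley graph into three branches. There is a fiber respecting isometry which exchanges two branches and fixes the third. Doing this independently in infinitely many disjoint places gives uncountably many fiber respecting isometries at infinite distance from one another. There are only countably many isomorphisms between finite index subgroups.
\end{remark}

\section{Applications}\label{applications}

We keep the standing assumption of Section 3. Let $G$ be a finitely generated group, $u\colon G\to\Gamma$ a quasi-isometry, and $\bar u$ a coarse inverse. The maps $f_\gamma(g)=u(\gamma\,\bar u(g))$, for $\gamma\in G$, form a proper cobounded quasi-action of $G$ on $\Gamma$.

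\subsection{Quasi-isometric rigidity: pairs and free-by-free groups}

\begin{proposition}\label{quasiaction}
Suppose that the maps $f_\gamma$ are fiber respecting with a common constant $D$. Then $\rho(\gamma)=\partial f_\gamma$ defines a homomorphism $\rho\colon G\to A$ with finite kernel, whose image is commensurable with $\Gamma$. In particular $G$ is virtually isomorphic to $\Gamma$.
\end{proposition}

\begin{proof}
By Lemma \ref{boundary}, $\rho$ is a homomorphism into $A$, and the elements $f_\gamma(1)^{-1}\rho(\gamma)$ form a bounded subset $\Sigma$ of $A$. This set is finite by Lemma \ref{bounded}. So $\rho(G)\subset\Gamma\Sigma$. The points $f_\gamma(1)$ are coarsely dense in $\Gamma$, so $\Gamma\subset\rho(G)\Sigma'$ for some finite set $\Sigma'$. This proves commensurability.

If $\rho(\gamma)=1$, then $f_\gamma(1)\in\Sigma^{-1}$. By properness, only finitely many $\gamma$ satisfy this.
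\end{proof}

The hypothesis holds if $u$ sends the left cosets of some subgroup $H<G$ uniformly Hausdorff close to cosets of $\F$. Indeed, every coset of $\F$ is then uniformly close to the image of a coset of $H$, and $G$ permutes the cosets of $H$.

Let $\phi,\psi$ be atoroidal fully irreducible elements with no common nonzero power. For all large $m,n$, the group $\langle\phi^m,\psi^n\rangle$ is free of rank two and its extension is hyperbolic \cite[Theorem 5.2]{BFH}. These are the groups of \cite{Gh} for the empty free factor system.

\begin{corollary}\label{freebyfree}
Let $\Gamma$ be one of these hyperbolic free-by-free groups. Every fiber respecting quasi-isometry of $\Gamma$ is at bounded distance from an isomorphism between finite index subgroups. If a quasi-isometry from a finitely generated group $G$ to $\Gamma$ sends the left cosets of some subgroup uniformly Hausdorff close to cosets of $\F$, then $G$ is virtually isomorphic to $\Gamma$.
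\end{corollary}

\begin{proof}
Apply Theorem A and Proposition \ref{quasiaction}.
\end{proof}

The same proof applies to the hyperbolic extensions of Dowdall and Taylor \cite{DT}, provided that the quotient is not virtually cyclic.

\subsection{Quasi-isometric rigidity: quotients which are not virtually free}

We need to know that certain groups cannot be coarsely separated by a subset of a tree. All cochains below have coefficients in $\Zt=\mathbb Z/2$, and $\mathrm d$ denotes the coboundary.

\begin{lemma}\label{separate}
Let $\Delta$ be an extension of $\F$ by a finitely presented one-ended group. Let $\chi\colon\Delta\to\Zt$ be a function, and let $Z$ be the set of edges of the Cayley graph on which $\chi$ changes value. Suppose that there is a coarse embedding $j$ of $Z$ into the vertex set of $T$. Then $\chi$ is constant outside a neighborhood of $Z$, whose radius depends only on $\Delta$ and the moduli of $j$.
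\end{lemma}

\begin{proof}
Put $R=\Delta/\F$. The module $H^q(\F;\Zt\Delta)$ vanishes for $q\ne1$. For $q=1$ it is a direct sum of copies of $H^1(\F;\Zt\F)$ permuted freely by $R$, so it is a free $\Zt R$-module. Since $R$ is finitely presented and one-ended, its cohomology with free coefficients vanishes in degrees $0$ and $1$. The Lyndon--Hochschild--Serre spectral sequence gives
\[H^1(\Delta;\Zt\Delta)=H^2(\Delta;\Zt\Delta)=0.\]

Consider the Cayley $2$-complex of a finite presentation of $\Delta$. The vanishing says that a finitely supported coboundary of degree $1$ or $2$ is the coboundary of a finitely supported cochain. Up to translation there are only finitely many cochains whose support has diameter below a given bound. So the primitive can be chosen with support within a distance of the original support that depends only on this bound. We always take the primitive of $0$ to be $0$.

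Let $\omega=\mathrm d\chi$, which is supported on $Z$. For a set $U$ of vertices of $T$, let $\omega_U$ be the restriction of $\omega$ to $j^{-1}(U)$. Choose $b$ such that edges of $Z$ in a common $2$-cell have images at most $b$ apart.

An edge $e$ of $T$ divides the vertices into two sets $U,U'$. Put $\eta_e=\mathrm d\omega_U=\mathrm d\omega_{U'}$. This cochain is supported on $2$-cells meeting both $j^{-1}(U)$ and $j^{-1}(U')$. Such cells meet the $j$-preimage of the $b$-neighborhood of $e$, which has uniformly bounded diameter. Hence $\eta_e=\mathrm d\kappa_e$, where $\kappa_e$ is supported uniformly close to this preimage.

For a vertex $v$ of $T$, decompose $\omega$ according to $v$ and the branches at $v$. This gives $\mathrm d\omega_{\{v\}}=\sum_{e\ni v}\eta_e$. So
\[\zeta_v=\omega_{\{v\}}+\sum_{e\ni v}\kappa_e\]
is a $1$-cocycle, and hence a coboundary. It is supported uniformly close to the preimage of the $(b+1)$-ball about $v$. Therefore $\zeta_v=\mathrm d\beta_v$, where $\beta_v$ is also supported uniformly close to that preimage.

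The sum $\beta=\sum_v\beta_v$ is locally finite and is supported uniformly close to $Z$. Each $\kappa_e$ occurs twice in $\sum_v\zeta_v$, so $\mathrm d\beta=\omega$. Thus $\chi+\beta$ is constant.
\end{proof}

\begin{theorem}\label{qirigid}
Let $Q$ be as in Theorem A. Suppose also that $Q$ is finitely presented, has infinitely many ends, and is not virtually free. Then every quasi-isometry of $\Gamma_Q$ is at bounded distance from an isomorphism between finite index subgroups. Every finitely generated group quasi-isometric to $\Gamma_Q$ is virtually isomorphic to $\Gamma_Q$.
\end{theorem}

\begin{proof}
By Theorem A and Proposition \ref{quasiaction}, it suffices to prove that every quasi-isometry $f\colon\Gamma\to\Gamma$ is fiber respecting, with $D$ depending only on the quasi-isometry constants. Below, ``uniformly'' allows dependence on $\Gamma$ and on these constants only.

By Dunwoody's theorem \cite{Du}, $Q$ acts cocompactly and without inversions on a tree $\mathcal T$, with finite edge stabilizers and with vertex stabilizers which are finite or one-ended. The vertex stabilizers are finitely presented. Call a vertex \emph{large} if its stabilizer is one-ended. A large vertex exists because $Q$ is not virtually free. Its orbit is infinite because $Q$ is not one-ended.

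Let $\Gamma$ act on $\mathcal T$ through $Q$. Choose representatives $o=v_1,\dots,v_k$ for the vertex orbits. For a vertex $v$ in the orbit of $v_i$, put
\[X_v=\{g\in\Gamma:gv_i=v\}.\]
This is a left coset of the stabilizer of $v_i$. Fix a finite symmetric generating set of $\Gamma$. Let $\mathcal E$ be a finite set of edges which meets every edge orbit, and contains the edges of all the segments $[o,v_i]$ and $[o,so]$, for $s$ a generator. For an edge $e$ put
\[Z_e=\{g\in\Gamma:g^{-1}e\in\mathcal E\}.\]
This is a finite union of cosets of $\F$, and $Z_{ge}=gZ_e$. As there are finitely many orbits of edges, we have the following.
\begin{enumerate}
\item[(a)] $Z_e$ is uniformly Hausdorff close to a coset of $\F$. It lies in a uniform neighborhood of $X_v$ for each endpoint $v$ of $e$.
\item[(b)] If $go$ and $g'o$ are on opposite sides of $e$, then every path from $g$ to $g'$ meets $Z_e$. If $g\in X_v$ and $e$ separates $go$ from $v$, then $g\in Z_e$.
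\item[(c)] If $e$ separates $v$ from $v'$, then the intersection of the $R$-neighborhoods of $X_v$ and $X_{v'}$ lies in the $R$-neighborhood of $Z_e$. This follows from (b).
\end{enumerate}
Call a subset of $\Gamma$ \emph{thin} if it lies in a bounded neighborhood of $\F$. If $v$ is large, neither $X_v$ nor $f(X_v)$ is thin. Indeed, the stabilizer of $v$ in $\Gamma$ is one-ended, so it does not coarsely embed in $T$.

\textbf{Step 1: for each large $v$ there is a large $w$ such that $f(X_v)$ lies in a uniform neighborhood of $X_w$.}
Fix an edge $e$, and color $g\in X_v$ according to the side of $e$ containing $f(g)o$. Give $X_v$ the Cayley graph structure of the stabilizer of which it is a coset. By (b), the edges on which the color changes are sent by $f$ uniformly close to $Z_e$. By (a), they coarsely embed in $T$ with uniform moduli.

Lemma \ref{separate} gives a uniform $R$ with the following property: for all $y\in f(X_v)$ at distance greater than $R$ from $Z_e$, the points $yo$ lie on one side of $e$. Such $y$ exist, since $f(X_v)$ is not thin. Orient $e$ towards that side.

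Pick $y_0\in f(X_v)$. Starting at $y_0o$, follow edges in their positive direction for as long as possible. Each edge $e$ traversed points away from $y_0o$, so $y_0$ is within distance $R$ of $Z_e$. This bounds the distance from $y_0o$ to $e$. The path therefore stops at a vertex $w$ towards which all incident edges point.

Let $y\in f(X_v)$. If $yo=w$, then $y\in X_w$. Otherwise $yo$ lies beyond some edge $e$ at $w$. Then $y$ is within distance $R$ of $Z_e$, and so uniformly close to $X_w$ by (a). Finally, $w$ is large because $f(X_v)$ is not thin.

\textbf{Step 2: $f$ respects fibers.}
Step 1 also applies to a coarse inverse $\bar f$. If $f(X_v)$ lies near $X_w$ and $\bar f(X_w)$ lies near $X_{v''}$, then $X_v$ lies near $X_{v''}$. Since $X_v$ is not thin, (c) forces $v''=v$. So distinct large vertices $v$ give distinct vertices $w$.

Fix two distinct large vertices $v,v'$. Every coset $g\F$ lies in a uniform neighborhood of both $X_{gv}$ and $X_{gv'}$. Hence $f(g\F)$ lies in a uniform neighborhood of both $X_w$ and $X_{w'}$, for some $w\ne w'$. By (c) and (a), it lies in a uniform neighborhood of a coset $g'\F$.

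In the same way, $\bar f(g'\F)$ lies in a uniform neighborhood of a coset of $\F$. That coset passes uniformly close to $g$, so it is uniformly Hausdorff close to $g\F$. Therefore $f(g\F)$ and $g'\F$ are uniformly Hausdorff close.
\end{proof}

\begin{remark}\label{examples}
Let $R<\Out(\F)$ be torsion free, finitely presented and one-ended, and suppose that $R$ fixes the conjugacy class of a nontrivial proper free factor. For instance, take the copy of $\mathbb Z^2$ generated by $a\mapsto ab$ and $a\mapsto ba$, where $a,b$ are basis elements and the other basis elements are fixed. Let $\psi$ be atoroidal and fully irreducible. Then $Q=\langle R,\psi^n\rangle$ is the free product $R*\mathbb Z$ for large $n$, and Theorem \ref{qirigid} applies to it.

This is the usual ping-pong argument. The element $\psi$ acts on the hyperbolic free factor complex as a loxodromic WPD element \cite{BF}, while $R$ fixes a vertex. So $R$ meets the maximal virtually cyclic subgroup containing $\psi$ trivially. By \cite{BFu}, the translates of a quasi-axis of $\psi$ by nontrivial elements of $R$ have uniformly bounded overlap with it. For large $n$, alternating words therefore trace quasigeodesics.
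\end{remark}

We end with the case left open. If $Q$ is virtually free there are no large vertices, and the proof of Theorem \ref{qirigid} says nothing. Suppose that $G$ is quasi-isometric to one of the free-by-free groups of Corollary \ref{freebyfree}. Must some finite index subgroup of $G$ respect the fibers uniformly? By Proposition \ref{quasiaction}, a positive answer would give full quasi-isometric rigidity for these groups.

\end{document}
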